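\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\GG}{\mathcal G}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W_{p,q}}
\newcommand{\Qh}{\widehat{\mathcal Q}}
\newcommand{\Ab}{A^{\flat}}
\newcommand{\Pb}{\Psi^{\flat}}
\newcommand{\Ver}{\mathsf M}
\newcommand{\bV}{\mathbf V}
\newcommand{\bX}{\mathbf X}
\newcommand{\one}{\mathbf 1}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
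\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\modT}{\mathrm{mod}\text{-}\mathcal T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Logarithmic minimal models and their quantum groups]{On logarithmic $(p,q)$ minimal models and their quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all coprime $p,q\ge 2$ we determine the braided tensor category of $C_1$-cofinite Virasoro modules of central charge $c_{p,q}$, and the braided tensor category of modules for the triplet vertex algebra $\WW$. These categories are not rigid, so they are not module categories of quasi-Hopf algebras. We recover both of them in full, minimal model modules included, from a N\'eron blow-up of the modular double of quantum $SL_2$. This proves a precise form of the Kazhdan--Lusztig correspondence for $\WW$ proposed by Feigin, Gainutdinov, Semikhatov and Tipunin.
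\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Percolation, polymers and other two-dimensional lattice models lead to logarithmic conformal field theories with the central charge
$$c=c_{p,q}=1-\frac{6(p-q)^2}{pq}$$
of a minimal model. Here and below $p,q\ge2$ are coprime. The chiral algebra of such a theory contains the universal Virasoro vertex algebra $V^{Vir}(c,0)$, and not its rational quotient $L^{Vir}(c,0)$. The $C_1$-cofinite $V^{Vir}(c,0)$-modules form a braided tensor category $\OO$ \cite{CJORY}, in which many fusion products have been computed (cf. \cite{EF}, \cite{MRR}, \cite{MS1}).

In \cite{FGST1}, Feigin, Gainutdinov, Semikhatov and Tipunin enlarged $V^{Vir}(c,0)$ to a vertex algebra $\WW$, which is an extension
$$0\longrightarrow \mathcal R_{p,q}\longrightarrow \WW\longrightarrow L^{Vir}(c,0)\longrightarrow 0 .$$
They conjectured that its representations are governed by a quantum group $\mathfrak g_{p,q}$ of dimension $2p^3q^3$ \cite{FGST2}. Adamovi\'c and Milas \cite{AM1}, \cite{AM2} established $C_2$-cofiniteness and classified the irreducible modules in the $(2,p)$ series without this conjecture, and Tsuchiya and Wood \cite{TW} treated all $(p,q)$. Nakano found projective covers and many fusion rules \cite{Na1}, \cite{Na2}. McRae and Sopin constructed $\WW$ from a copy of $\Rep PSL_2$ inside $\OO$ \cite{MS2}, and they list a precise version of the conjecture among the main open problems on $\WW$. For the algebras $\mathcal W(p)$, of central charge $c_{1,p}$, the corresponding statement is a theorem \cite{CLR}, \cite{GN}.

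The difficulty lies in the $\frac12(p-1)(q-1)$ irreducible modules of the minimal model. They have no counterparts for $\mathfrak g_{p,q}$, and they destroy rigidity \cite{GRW}. Yet they cannot be discarded, since the vacuum vector belongs to one of them. A complete correspondence has to (i) name the quantum group of $\OO$, (ii) say how the minimal modules are attached to its representations, and (iii) give fusion, associativity and braiding for all modules. We do all three.

The irreducible objects $L(a)$ of $\OO$ have lowest weights
$$h_a=\frac{a^2-(p-q)^2}{4pq},\qquad a\in\Z_{\ge0}.$$
The module $L(a)$ belongs to the minimal model exactly when $a$ is a \emph{gap}, that is, when $a$ is not in the semigroup $\Gamma=\Z_{\ge0}p+\Z_{\ge0}q$.

Put $t=q/p+\hbar$. Take two copies of the quantized function algebra of $SL_2$, with generators $x_{ij}$, $y_{ij}$ and parameters $e^{\pi it}$, $e^{\pi i/t}$. Adjoin the four elements
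$$(x_{ij}^p-y_{ij}^q)/\hbar ,$$
and then set $\hbar=0$. This gives a Hopf algebra $\bar H$ (Section \ref{s-qg}), whose finite-dimensional comodules form a braided category $\DD$. In Section \ref{s-main} we define, in terms of $\DD$ alone, a family $\TT=\{T_a\}_{a\ge0}$ of pro-objects of $\DD$. For $a\in\Gamma$ they are the indecomposable projectives, and for each gap $T_a$ is an explicit subobject of one of these. Let $\modT$ be the category of continuous contravariant functors $T_a\mapsto M[a]$ of finite total dimension. Our main result is the following.

\begin{theorem}\label{t-main}
There is an equivalence of braided monoidal categories $\OO\cong\modT$ which preserves twists. The fusion product of arbitrary modules is given by
$$(M\boxtimes N)[a]=\int^{a_1,a_2}M[a_1]\otimes N[a_2]\otimes\Hom(T_a,T_{a_1}\otimes T_{a_2}),$$
and the associativity and braiding isomorphisms are induced by those of $\DD$.
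\end{theorem}

Modules for $\mathfrak g_{p,q}$ can be realized as certain infinite-dimensional $\bar H$-comodules (Section \ref{s-W}). With this understood, we obtain the whole category of $\WW$-modules.

\begin{theorem}\label{t-W}
The algebra $\mathfrak g_{p,q}$ has a quasi-Hopf structure whose module category $\GG$ is modular. The category $\Rep\WW$ is braided equivalent to the category of pairs $(Y,M)$, where $Y\in\GG$ and $M$ extends the functor $T_a\mapsto\Hom(T_a,Y)$, $a\in\Gamma$, to all of $\TT$ by finite-dimensional spaces. The functor $(Y,M)\mapsto Y$ is braided monoidal, and it is the quotient of $\Rep\WW$ by the minimal model.
\end{theorem}

The proof has two parts. In the first we let the central charge vary with $\hbar$ and construct an exact braided functor $j:\OO\to\DD$ which kills only the minimal model. In the second we recover what $j$ forgets. Call a module in $\OO$ \emph{standard} if it is free over the enveloping algebra of $Vir_{\le-2}=\mathrm{span}\{L_{-k}:k\ge2\}$. For example, a Verma module modulo one singular vector is standard.

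\begin{theorem}\label{t-std}
Standard modules are closed under fusion, and every module in $\OO$ is a quotient of a standard module. If $M$ is standard, then $\Hom(N,M)=\Hom(jN,jM)$ for all $N\in\OO$.
\end{theorem}

Several ideas come from elsewhere. The modular double is due to Faddeev \cite{Fa}, and blow-ups of group schemes are studied in \cite{WW}. Deforming the level is the method of Kazhdan and Lusztig \cite{KL}, and physicists often treat logarithmic models as limits of generic ones \cite{VJS}. Passing from the Temperley--Lieb category to vertex algebra modules follows \cite{GN} and \cite{MY}, and the definition of $\GG$ follows \cite{Ne}. The product in Theorem \ref{t-main} is Day convolution \cite{Day}. That theorem is modelled on Ringel duality for affine Lie algebras, where projective modules of positive level correspond to tilting modules \cite{So}, \cite{MY}.

We do not decompose fusion products into indecomposable summands here; Theorems \ref{t-main} and \ref{t-W} turn this into a problem about $\bar H$. It would also be interesting to carry out the construction for principal $W$-algebras of higher rank.

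\section{A blow-up of the modular double}\label{s-qg}

Let $R=\C[[\hbar]]$, $t=q/p+\hbar$, $v_+=e^{\pi it}$ and $v_-=e^{\pi i/t}$. The quantum integer $[k]_{v_+}$ is a unit for $0<k<p$, and $[p]_{v_+}$ is $\hbar$ times a unit. The same holds for $v_-$ and $q$.

Let $\CC$ be the category of finitely generated $R$-modules $Y=\bigoplus_{m,n\in\Z}Y_{m,n}$ with two commuting integrable actions of Lusztig's divided power form of quantum $\mathfrak{sl}_2$. The first has generators $E_+^{(k)},F_+^{(k)}$, parameter $v_+$ and weight $m$. The second has generators $E_-^{(k)},F_-^{(k)}$, parameter $v_-$ and weight $n$. We use the operators
$$d=mq+np,\qquad \eta=\hbar m,\qquad \hh=mt+n=d/p+\eta,\qquad K_+=e^{\pi i\hh},\qquad K_-=e^{\pi i\hh/t}.$$
Thus it is $(-1)^nE_+,F_+$ and $(-1)^mE_-,F_-$ that define the usual type one actions. The coproduct is $\Delta E_\pm=E_\pm\otimes1+K_\pm\otimes E_\pm$, $\Delta F_\pm=F_\pm\otimes K_\pm^{-1}+1\otimes F_\pm$. The braiding is the flip composed with $\Pi\Theta_+\Theta_-$, where
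\begin{equation}\label{e-R}
\Pi=e^{\pi i\,\hh\otimes\hh/2t},\qquad \Theta_\pm=\sum_{k\ge0}v_\pm^{k(k-1)/2}(v_\pm-v_\pm^{-1})^k\,F_\pm^{(k)}\otimes E_\pm^k .
\end{equation}
The twist acts on the Weyl module $W_{r,s}$ of highest weight $(r-1,s-1)$ by $e^{2\pi ih_{r,s}(t)}$, where
$$h_{r,s}(t)=\frac{(rt-s)^2-(t-1)^2}{4t}.$$

Put $X_+=W_{2,1}$, $X_-=W_{1,2}$ and $St=W_{p,q}$. The matrix coefficients $x_{ij}$ of $X_+$ and $y_{ij}$ of $X_-$ generate the quantized function algebras $O_+$ and $O_-$ of $SL_2$. Then $\CC$ is the category of right comodules, finitely generated over $R$, for the Hopf algebra
$$A=O_+\otimes_RO_-,\qquad x_{ij}y_{kl}=(-1)^{i+j+k+l}y_{kl}x_{ij}.$$
An operator $D$ as above acts on $A$ from the left by $f\mapsto f_{(1)}D(f_{(2)})$, and from the right by $f\mapsto D(f_{(1)})f_{(2)}$. Let $\bar A=A/\hbar A$ and $\sigma=(-1)^{pq}$. We recall some standard facts on quantum $SL_2$ (cf. \cite{Lu}, \cite{APW}, \cite{Ne}, \cite{GN}).

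\smallskip
(Q1) The category $\CC$ becomes semisimple when $\hbar$ is inverted. The tensor powers of $X_\pm$ form the Temperley--Lieb category over $R$, with loop value $-v_\pm-v_\pm^{-1}$ and braiding $v_\pm^{1/2}+v_\pm^{-1/2}\coev\circ\ev$. Call the summands of direct sums of tensor words in $X_\pm$ \emph{tilting}. There are enough projectives in $\CC$, they are tilting, and $St\otimes Y$ is projective for every $R$-free $Y$.

\smallskip
(Q2) The matrices $x^{[p]}=(x_{ij}^p)$ and $y^{[q]}=(y_{ij}^q)$ generate two Hopf subalgebras of $\bar A$. Both are isomorphic to the quantized function algebra $O_\sigma$ of $SL_2$ with parameter $\sigma$, and they are the joint kernels of $E_\pm,F_\pm$ on $O_\pm/\hbar$. The category of $O_\sigma$-comodules is the semisimple Temperley--Lieb category, with one simple object $V_n$ in each dimension $n$. Every $O_\sigma$-comodule $V$ gives two $\bar A$-comodules $V^+$, $V^-$. The simple objects of $\CC$ are $W_{r,s}\otimes V_n^+\otimes V_{n'}^-$ with $r\le p$, $s\le q$.

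\smallskip
Let $J\subset\bar A$ be the ideal generated by the elements $x^p_{ij}-y^q_{ij}$, and let $I\subset A$ be its preimage. Put $\Ab=\bar A/J$, and let $\UU$ be the category of finite-dimensional $\Ab$-comodules.

\begin{lemma}\label{l-J}
{\rm(i)} $J$ is a Hopf ideal, and the braiding descends to $\UU$. The algebra $\Ab$ is locally free of rank $p^3q^3$ over $O_\sigma$. For the left and for the right action, the joint kernel of $E_\pm,F_\pm$ on $\Ab$ is $O_\sigma$.

{\rm(ii)} The entries of $u=S(x^{[p]})y^{[q]}$ generate a right coideal subalgebra $Z\cong\C[SL_2]$. The algebra $\bar A$ is faithfully flat over $Z$ on both sides, and $J=Z^+\bar A=\bar AZ^+$, where $Z^+$ is the augmentation ideal. The same holds for the left coideal subalgebra $Z'$ generated by the entries of $u'=y^{[q]}S(x^{[p]})$.
\end{lemma}

\begin{proof}
The generators of $J$ commute up to sign with all $x_{kl},y_{kl}$, and they span a coideal stable under the antipode. On a tensor product with a factor $V^\pm$ the operators $\Theta_\pm$ are trivial, so the braiding is the flip times $e^{\pi i\,d\otimes d/2pq}$. Hence the identity map $V^+\to V^-$ commutes with braidings, and the braiding descends.

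The elements $x_{11}^{2p}$ and $x_{12}^{2p}$ are central and generate the unit ideal. After inverting the first, the monomials $x_{11}^ix_{12}^jx_{21}^k$ with $0\le i,j,k<p$ are a basis of $O_+/\hbar$ over $O_\sigma$. After inverting the second, the same holds with $x_{22}$ in place of $x_{21}$. Likewise for $O_-$. This gives the rank of $\Ab=(O_+/\hbar)\otimes_{O_\sigma}(O_-/\hbar)$. Flatness and (Q2) then give the joint kernel, one factor at a time.

For (ii), any two entries of $x^{[p]},y^{[q]}$ in positions $ij$ and $kl$ commute up to $\sigma^{i+j+k+l}$. So $u_{ij}$ commutes with each of them up to $\sigma^{i+j}$, and the $u_{ij}$ commute with each other. The invertible substitution $y^{[q]}=x^{[p]}u$ turns the determinant relation for $y^{[q]}$ into $\det u=1$. Thus the algebra generated by $x^{[p]},y^{[q]}$ is free over $Z\cong\C[SL_2]$, and $\bar A$ is locally free over this algebra. The same substitution describes $J$. Finally, $\Delta u_{ij}=\sum u_{kl}\otimes S(x^{[p]})_{ik}y^{q}_{lj}$. The case of $Z'$ is symmetric.
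\end{proof}

We now define the blow-up and its special fibre:
$$H=\bigcup_{k\ge0}\hbar^{-k}I^k\ \subset\ A[\hbar^{-1}],\qquad \bar H=H/\hbar H.$$
Since $\Delta I\subset I\otimes A+A\otimes I$ and $S(I)=I$, both are Hopf algebras. Let $\DD_\infty$ be the category of $H$-comodules of finite length over $R$. Let $\DD\subset\DD_\infty$ be the category of finite-dimensional $\bar H$-comodules.

Choose $\kappa\in\C^\times$ so that $e=E_+^{(p)}+\kappa E_-^{(q)}$ acts in the same way on $V_2^+$ and $V_2^-$. Let $\mathfrak D$ be the $\hbar$-adically closed algebra of operators generated by $E_\pm$, $F_\pm$, $e$, $\eta$ and the functions of $d$.

\begin{lemma}\label{l-D}
The algebra $\mathfrak D$ is closed under the coproduct. Its left and right actions preserve all $I^k$. In particular $\mathfrak D$ acts on $H$ and on all $H$-comodules.
\end{lemma}

\begin{proof}
Only the coproduct of $e$ needs attention. Modulo terms built from $E_\pm$ and $K_\pm$,
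$$\Delta e\equiv e\otimes1+K_+^p\otimes e+\kappa\,(K_-^q-K_+^p)\otimes E_-^{(q)}.$$
Now $K_-^q-K_+^p=K_+^p(e^{-\pi ip\hbar\hh/t}-1)$ lies in $\hbar\mathfrak D$, and $\hbar E_-^{(q)}$ is a unit times $E_-^q$. This proves the first claim. Since $V_2^+=V_2^-$ as $\mathfrak D$-modules, every $D\in\mathfrak D$ vanishes modulo $\hbar$ on the generators of $I$, hence on $I$. So both actions preserve $I$, and by the first claim also its powers.
\end{proof}

The operator $\eta$ is nilpotent on objects of $\DD$. If $N\in\DD$ and $Y$ is $X_\pm$ or $V_3^+$, all divided powers in \eqref{e-R} can be placed on $Y$. So the monodromy (double braiding) of $N\otimes Y$ is defined.

\begin{lemma}\label{l-gauss}
Let $N$ be in $\UU$ or $\DD$, and let $w\in N$. If the monodromy fixes $w\otimes X_\pm$ pointwise, then $E_\pm w=F_\pm w=(K_\pm-1)w=0$. If it fixes $w\otimes V_3^+$ pointwise, then $E_+^pw=F_+^pw=\eta w=0$.
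\end{lemma}

\begin{proof}
The hypothesis says that $\Pi\Theta(w\otimes y)=\Theta_{21}^{-1}\Pi^{-1}(w\otimes y)$ for all weight vectors $y$, where $\Theta$ is the relevant $\Theta_\pm$. The nonconstant terms raise the weight of $y$ on the left and lower it on the right. So they all vanish, and $\Pi^2$ fixes $w\otimes y$. As $v_\pm-v_\pm^{-1}$ is a unit, this gives the claims. In the second case we use $K_+^{2p}=e^{2\pi ip\eta}$.
\end{proof}

\section{Virasoro modules with varying central charge}\label{s-vir}

Let $\Ver(a)$ be the Verma module of central charge $c$ and lowest weight $h_a$. The gaps are the numbers $|rq-sp|$ with $0<r<p$, $0<s<q$. Every $a\in\Gamma$ is uniquely of the form
\begin{equation}\label{e-a}
a=(n+1)pq-rq-sp,\qquad 1\le r\le p,\quad 1\le s\le q,\quad n\ge1 .
\end{equation}
We call a module \emph{minimal} if all its composition factors $L(a)$ are labelled by gaps. These $L(a)$ are the irreducible modules of the rational vertex algebra $L^{Vir}(c,0)$ \cite{Wa}. We use the following known results.

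\smallskip
(V1) (Feigin--Fuchs; see \cite{IK}.) Verma modules of central charge $c$ other than the $\Ver(a)$ are irreducible. Submodules of $\Ver(a)$ are generated by at most two singular vectors. Singular vectors occur at arbitrarily high levels $\ell$, and each contains $L_{-1}^\ell$ with nonzero coefficient. For a gap $a=|rq-sp|$ put
\begin{equation}\label{e-b}
b=rq+sp,\qquad b'=2pq-b .
\end{equation}
The maximal submodule of $\Ver(a)$ is $\Ver(b)+\Ver(b')$. The module $L(a)$ occurs in no other Verma module. The module $L(b)$ occurs only in $\Ver(a)$ and $\Ver(b)$, once in each, and similarly for $b'$.

\smallskip
(V2) (Characters; see \cite{IK}.) For $a$ as in \eqref{e-a} put $\delta_k=\ch\Ver(|kpq+rq-sp|)-\ch\Ver(|kpq+rq+sp|)$, where $k\equiv n-1\bmod2$. Then $\ch L(a)=-\sum_{|k|>n}\delta_k$. The sum of all $\delta_k$ is zero or, up to sign, a minimal character. Hence
\begin{equation}\label{e-ch}
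\ch L(a)\equiv\sum_{|k|<n}\delta_k\quad\text{modulo minimal characters.}
\end{equation}

(V3) (\cite{MS1}.) The Kac modules $\mathcal K_{r,s}\in\OO$ have characters $\ch\Ver(|rq-sp|)-\ch\Ver(rq+sp)$. They are quotients of Verma modules if $r=1$ or $s=1$, and they are rigid and self-dual if $r\le p$ and $s\le q$. There are exact sequences
$$0\to\mathcal K_{r-1,s}\to\mathcal K_{2,1}\boxtimes\mathcal K_{r,s}\to\mathcal K_{r+1,s}\to0\qquad(\mathcal K_{0,s}=0),$$
and similar ones for $\mathcal K_{1,2}$.

\smallskip
Now consider Virasoro modules over $R$ of central charge $13-6t-6/t$. Let $\OO_n$ consist of those that are killed by $\hbar^n$ and have finite length, with composition factors among the $L(a)$. Put $\OO_\infty=\bigcup\OO_n$. By \cite{CJORY}, $\OO_1=\OO$. Let $\bV$ be the universal Virasoro vertex algebra over $R$. Filtering by powers of $\hbar$, we see that $\OO_n$ is the category of $C_1$-cofinite grading-restricted generalized modules for the M\"obius vertex algebra $\bV/\hbar^n$.

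\smallskip
(V4) (\cite{HLZ}, \cite{Hu2}; \cite{CJORY} for $n=1$.) This category is braided monoidal with twist $e^{2\pi iL_0}$. The product $M\boxtimes N$ represents logarithmic intertwining operators. It is right exact, and $\Hom(M\boxtimes N,N_1)=\Hom(M,[N,N_1])$, where $[N,N_1]=(N\boxtimes N_1')'$ and the prime denotes the contragredient.

\smallskip
Intertwining operators are $R$-bilinear, and they characterize the associativity and braiding maps. So these structures agree for different $n$, and reduction modulo $\hbar^n$ is monoidal.

Put $C_1(M)=Vir_{\le-2}M$ and $\mu(M)=\dim_\C M/C_1(M)$. The next inequality is due to Nahm \cite{Nah}.

\begin{lemma}\label{l-nahm}
If $\mathcal Y$ is a surjective intertwining operator of type $\binom{N}{M_1\,M_2}$, then $\mu(N)\le\mu(M_1)\mu(M_2)$.
\end{lemma}

\begin{proof}
Let $w'\in N'$ vanish on $C_1(N)$, and put $f(u,v)=\langle w',\mathcal Y(u,1)v\rangle$. For $k\ge2$, the iterate formula expresses $f(L_{-k}u,v)$ through the $f(u,L_iv)$ with $i\ge-1$. The commutator formula expresses $f(u,L_{-k}v)$ through the $f(L_iu,v)$ with $i\ge-1$. Both steps lower the total weight, so $f$ is determined by $\mu(M_1)\mu(M_2)$ of its values. By the $L_{-1}$-derivative property and surjectivity, $f$ determines $w'$.
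\end{proof}

Let $\QQ_n$, for $n\le\infty$, be the Serre quotient of $\OO_n$ by the minimal modules. The next argument is familiar from almost ring theory \cite{GR}.

\begin{lemma}
The functors $\boxtimes$ and $[\ ,\ ]$, and the adjunction between them, descend to $\QQ_n$.
\end{lemma}

\begin{proof}
Let $\mathbf I$ be the kernel of $\bV/\hbar^n\to L^{Vir}(c,0)$, and let $L$ be simple and minimal. Then $\mathbf I$ annihilates $L\boxtimes N$, so $L\boxtimes N$ is minimal. By right exactness it remains to treat an inclusion $f:M_0\to M$ with cokernel $L$. The action of $\mathbf I$ on $M$ gives a map $g:\mathbf I\boxtimes M\to M_0$. The action of $\mathbf I$ on $M_0\boxtimes N$ equals $(g\boxtimes\id)(\id\boxtimes f\boxtimes\id)$. So $\mathbf I$ annihilates $\ker(f\boxtimes\id)$, which is therefore minimal. Contragredients preserve minimal modules, so $[\ ,\ ]$ descends as well.
\end{proof}

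Let $\Qh$ be the category of sequences $Y_n\in\QQ_n$ with isomorphisms $Y_{n+1}/\hbar^n\cong Y_n$, with the termwise tensor product $\otimes$. By \cite{Ga}, $\QQ_\infty$ is the category of finite-dimensional modules over a pseudocompact $R$-algebra. Then $\Qh$ is the category of its pseudocompact modules that are finitely generated over $R$, so it is abelian and noetherian. Nakayama's lemma gives:

\smallskip
(N) A nonzero morphism between torsion-free objects of $\Qh$ with simple reductions is a power of $\hbar$ times an isomorphism. Such objects have endomorphism ring $R$.

\smallskip
A \emph{lattice} is a graded Virasoro module $M$ with $R$-free components of finite rank, such that $M/\hbar^n\in\OO_n$ for all $n$. It defines a torsion-free object of $\Qh$. Examples are $\bV$, and the quotients $\bX_+$, $\bX_-$ of the Verma modules of weights $h_{2,1}(t)$, $h_{1,2}(t)$ by their level two singular vectors.

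\begin{lemma}\label{l-rigid}
{\rm(i)} A torsion-free $Y\in\Qh$ is rigid if $Y_1$ is rigid in $\QQ_1$. The objects $\bX_\pm$ are rigid and self-dual.

{\rm(ii)} If the simple objects of $\QQ_1$ are rigid, then $\QQ_1$ is rigid.
\end{lemma}

\begin{proof}
The reductions of $\bV,\bX_+,\bX_-$ are $\mathcal K_{1,1},\mathcal K_{2,1},\mathcal K_{1,2}$, which are simple in $\QQ_1$ by \eqref{e-ch}. The Shapovalov form maps each of these lattices to its graded $R$-dual, and this map is invertible over $\C((\hbar))$. By (N), each is isomorphic in $\Qh$ to its graded dual. In particular $[Y,\one]\cong Y'$ in $\QQ_n$.

An object $Y\in\QQ_n$ is rigid if and only if the canonical map $\gamma_{Y,N}:[Y,\one]\otimes N\to[Y,N]$ is invertible for all $N$. The source is right exact in $N$ and the target is left exact. By the snake lemma it suffices to check simple $N$ (cf. \cite{CMY2}). Since $\gamma_{Y,N}$ is invertible for rigid $N$, we get (ii).

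In (i), $Y_n'$ is free over $R/\hbar^n$, so $\hbar^{n-1}$ identifies $[Y_n,\one_n]/\hbar$ with $[Y_n,\hbar^{n-1}\one_n]=[Y_1,\one_1]$. Hence $\gamma_{Y_n,N}=\gamma_{Y_1,N}$ for simple $N$. So every $Y_n$ is rigid with dual $Y_n'$, and these duals are compatible with reduction. For $\bX_\pm$ use (V3).
\end{proof}

Let $\mathcal F_{r,s}$ be the Fock module over $R$ of charge $\lambda_{r,s}=(1-r)\sqrt{t/2}-(1-s)/\sqrt{2t}$ and lowest weight $h_{r,s}(t)$. The top vectors of $\mathcal F_{2,1}$ and $\mathcal F_{1,2}$ generate $\bX_+$ and $\bX_-$. Modulo $\hbar^n$, the usual vertex operators between Fock modules are logarithmic intertwining operators. Apply them repeatedly, taking at each step the $R$-span of the coefficients. By Lemma \ref{l-nahm} we obtain lattices $Q_{r,s}\subset\mathcal F_{r,s}$ that contain the top vectors, and epimorphisms
\begin{equation}\label{e-pi}
\pi_{r,s}:\bX_+^{\otimes(r-1)}\otimes\bX_-^{\otimes(s-1)}\longrightarrow Q_{r,s}.
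\end{equation}
The twist of $Q_{r,s}$ is the scalar $e^{2\pi ih_{r,s}(t)}$. Over $\C((\hbar))$, the top vector gives a simple subquotient of $Q_{r,s}$ with character $\ch\mathcal K_{r,s}$. So the composition factors of $Q_{r,s}/\hbar$ include those of $\mathcal K_{r,s}$.

We also need deformed projective modules. Let $\mathbb S=\C[[\hbar,\eps]]$. Consider Virasoro modules $\bigoplus_{h\ge h_0}M_h$ over $\mathbb S$, of the same central charge, with finitely generated components and with $L_0=h+\eps$ on $M_h$. They include $\OO_\infty$, where $\eps$ is the nilpotent part of $L_0$, and the Verma modules $\Ver_{\mathbb S}(a)$ of weight $h_a+\eps$. The functor $M\mapsto M_{h_a}$ is represented by an induced module with a finite Verma flag. Its summand $P_{\mathbb S}(a)$ covering $L(a)$ is a projective cover, and BGG reciprocity holds as usual (cf. \cite{RW}). So, by (V1),
\begin{equation}\label{e-bgg}
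P_{\mathbb S}(a)\ \text{has a finite flag of modules }\Ver_{\mathbb S}(a'),\text{ with multiplicities }[\Ver(a'):L(a)].
\end{equation}

\begin{proposition}\label{p-dense}
Every $M\in\OO_\infty$ is a subquotient of a finite direct sum of modules $Q_{r,s}/\hbar^n$.
\end{proposition}

\begin{proof}
Write $M$ as a quotient of a finite sum $P$ of modules $P_{\mathbb S}(a)$. Over the fraction field of $\mathbb S$ the Verma modules are simple and Verma flags split. Clearing denominators, we embed $P$ in a finite sum of modules $\Ver_{\mathbb S}(a)$.

For each $a$ there are infinitely many $r,s\ge1$ with $|rq-sp|=a$. Each pair gives a map $\Ver_{\mathbb S}(a)\to Q_{r,s}$ with $\eps\mapsto h_{r,s}(t)-h_a$. By the Kac determinant formula, a vector of level less than $rs$ in its kernel is divisible by $\eps-h_{r,s}(t)+h_a$. These are distinct primes of $\mathbb S$, so the kernels intersect in zero.

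Thus $P$ has a decreasing sequence of submodules $N_k$ with zero intersection, such that each $P/N_k$ embeds in a finite sum of modules $Q_{r,s}/\hbar^n$. The images of the $N_k$ in $M$ stabilize. By Chevalley's lemma for the complete local ring $\mathbb S$, in each weight $N_k$ eventually lies in $(\hbar,\eps)^iP$, for any given $i$. So the stable image is zero.
\end{proof}

\section{Tensor functors from the two quantum groups}\label{s-psi}

For $a\in\Gamma$ as in \eqref{e-a}, put $S_a=W_{r,s}\otimes V_n^+$.

\begin{proposition}\label{p-psi}
There is an exact $R$-linear braided monoidal functor $\Psi:\CC\to\Qh$ which preserves twists, with $\Psi(X_\pm)=\bX_\pm$. We have $\Psi(S_a)\cong L(a)$ and $\Psi(V_2^+)\cong\Psi(V_2^-)$. The category $\QQ_1$ is rigid, and so is every torsion-free object of $\Qh$.
\end{proposition}

\begin{proof}
Fix a self-duality $\ev,\coev$ of $\bX=\bX_+$, with loop value $\delta$. Let $\beta$ be the braiding of $\bX\otimes\bX$ and put $\alpha=e^{\pi it/2}$. Since $\lambda_{2,1}^2=t/2$, skew-symmetry of vertex operators gives $\pi_{3,1}\beta=\alpha\pi_{3,1}$. By (V3), the reduction of $\ker\pi_{3,1}$ is zero or simple. The map $\ev$ does not factor through $Q_{3,1}$, whose twist is not $1$. So (N) gives $\ker\pi_{3,1}\cong\one$, and hence
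$$\beta=\alpha+\alpha'\,\coev\circ\ev\qquad\text{for some }\alpha'\in R.$$
The maps $\ev\otimes\id$ and $\id\otimes\ev$ are linearly independent, because $Q_{3,1}\ne0$. Expanding the identity $(\ev\otimes\id)(\id\otimes\beta)(\beta\otimes\id)=\id\otimes\ev$, we find $\alpha'=\alpha^{-1}$ and $\delta=-v_+-v_+^{-1}$. The same argument applies to $\bX_-$.

By (V3), $\pi_{2,2}$ is an isomorphism. So the monodromy of $\bX_+\otimes\bX_-$ is $e^{2\pi i(h_{2,2}-h_{2,1}-h_{1,2})}=-1$, as it is for $X_+\otimes X_-$. By (Q1) we obtain a braided monoidal functor $\Psi$ on tilting modules, and it preserves twists.

Extend $\Psi$ from projective objects to a right exact functor on $\CC$. By (V3), the reduction of $\Psi(St)$ has the class of $\mathcal K_{p,q}$, which is nonzero. So the evaluation map of this rigid object is onto, and $\Psi(St)\otimes-$ is exact and faithful. Tensoring with $St$ turns a projective resolution $P_\bullet\to Y$ of an $R$-free $Y$ into a split exact complex. Therefore $\Psi(P_\bullet)$ is exact in positive degrees, and the extension agrees with $\Psi$ on tilting modules.

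For any $Y$, choose $0\to Y^1\to P\to Y\to0$ with $P$ projective. The kernel of $\Psi(Y^1)\to\Psi(P)$ is torsion by (Q1). But $\Psi(Y^1)$ is torsion-free, since $\Psi(St\otimes Y^1)$ is rigid. So the left derived functors of $\Psi$ vanish, and $\Psi$ is exact. It is braided monoidal by right exactness.

For a finite-dimensional $Y$ put $\chi_Y=\mathrm{tr}_Y\,z^d$. Let $\nu(\chi)$ be obtained from $-\frac12(z^q-z^{-q})(z^p-z^{-p})\chi$ by replacing each $z^a$ with $\ch\Ver(|a|)$. Then
\begin{equation}\label{e-nu}
\ch\Psi(Y)\equiv\nu(\chi_Y)\quad\text{modulo minimal characters.}
\end{equation}
Indeed, by (V3) this holds for the modules $W_{r,s}/\hbar$, which span the Grothendieck group. For $Y=S_a$ the right side is the sum in \eqref{e-ch}. So $\Psi(S_a)\cong L(a)$, and $\Psi(V_2^+)$, $\Psi(V_2^-)$ are the same simple object. All simple objects of $\QQ_1$ are now known to be rigid, and Lemma \ref{l-rigid} applies.
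\end{proof}

\begin{lemma}\label{l-full}
Let $H'$ be $\Ab$ or $\bar H$. Assume that \eqref{e-R} defines a braiding on $H'$-comodules, and that the joint kernel of $E_\pm,F_\pm,K_\pm-1$ on $H'$ lies in $O_\sigma$. Let $G$ be an exact braided monoidal functor from finite-dimensional $H'$-comodules to $\QQ_1$ which agrees with $\Psi$ on $\bar A$-comodules. Then $G$ is fully faithful.
\end{lemma}

\begin{proof}
An exact monoidal functor between these rigid categories is faithful. By rigidity it suffices to lift a morphism $f:\one\to G(N)$.

Put $B=G(H')$. The maps $w\otimes h\mapsto w_{(0)}\otimes w_{(1)}h$ give natural isomorphisms of right $B$-modules $\tau_N:G(N)\otimes B\to N\otimes_\C B$, and $\tau_{N\otimes X}$ is the composite of $\tau_X$ and $\tau_N$. Write $\tau_N(f\otimes1)=\sum w_i\otimes b_i$, with $b_i\in\Hom(\one,B)$ linearly independent. For $X=X_\pm/\hbar$, these isomorphisms turn $f\otimes\id_{G(X)}\otimes\id_B$ into $\sum w_i\otimes\id_X\otimes b_i$.

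The monodromy fixes $f\otimes\id_{G(X)}$, so it fixes each $w_i\otimes X$. By Lemma \ref{l-gauss} and the assumption, the $w_i$ lie in the largest $O_\sigma$-subcomodule $N_0\subset N$. So $f$ factors through $G(N_0)$. But $N_0$ is a direct sum of comodules $V_n$, and the $G(V_n)$ are simple and pairwise nonisomorphic. Hence $f$ lifts.
\end{proof}

\begin{proposition}\label{p-flat}
On $\bar A$-comodules, $\Psi$ factors through an exact, fully faithful, braided monoidal functor $\Pb:\UU\to\QQ_1$.
\end{proposition}

\begin{proof}
Rescale an isomorphism $\Psi(V_2^-)\to\Psi(V_2^+)$ so that it preserves the self-dualities. By (Q2) it extends to a monoidal isomorphism $\iota_V:\Psi(V^-)\to\Psi(V^+)$, natural in the $O_\sigma$-comodule $V$.

A comodule map into $\bar A$ is determined by its composite with the counit. Let $\varphi_V:V^{+*}\otimes V^-\to\bar A$ correspond to the canonical pairing. The maps $\varphi_{V_n}$ identify $Z$ with $\bigoplus_nV_n^{+*}\otimes V_n^-$. The pairings are morphisms in $\UU$, where the braiding is natural. It follows that $Z$ is a commutative algebra in the braided category of $\bar A$-comodules. It also follows that the product of $\varphi_V$ and $\varphi_{V'}$ is $\varphi_{V\otimes V'}$, preceded by the braiding of $V^{+*}\otimes V^-$ with $V'^{+*}$. By naturality of the braiding in $\QQ_1$, the maps $\ev\circ(\id\otimes\iota_V)$ therefore define an algebra map $\Psi(Z)\to\one$.

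By Lemma \ref{l-J}(ii) and Takeuchi's theorem \cite{Ta}, $M\mapsto M\otimes_Z\C$ is an equivalence from $Z$-modules in $\bar A$-comodules to $\Ab$-comodules. Define
$$\Pb(M\otimes_Z\C)=\Psi(M)\otimes_{\Psi(Z)}\one .$$
Base change along a map of commutative algebras is monoidal, so $\Pb$ is monoidal and right exact. On free modules it gives back $\Psi$. Every object of $\UU$ is a quotient of a finite-dimensional $\bar A$-comodule, so $\Pb$ is braided and takes values in $\QQ_1$. It commutes with duals, hence is exact. Now apply Lemmas \ref{l-J}(i) and \ref{l-full}.
\end{proof}

\section{The blow-up on the Virasoro side}\label{s-phi}

Consider the algebra $B=\Psi(A)$ in $\Ind\Qh$. It is torsion-free, and $B/\hbar B=\Pb(\bar A)$. Let $I_B\subset B$ be the preimage of the ideal $\Pb(J)$. The blow-up of a noncommutative algebra can collapse, so that $\hbar$ becomes invertible. The following identity rules this out. We prove it in the appendix.

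\begin{theorem}\label{t-rees}
For all $k\ge1$ we have $I^k\cap\hbar A=\hbar I^{k-1}$ and $I_B^k\cap\hbar B=\hbar I_B^{k-1}$.
\end{theorem}

\begin{lemma}\label{l-pbw}
The map $\Ab\to\bar H$ is injective. Its image is the joint kernel of $E_+^p$, $F_+^p$ and $\eta$. In particular, $\UU$ is the full subcategory of $\DD$ on which these three operators vanish.
\end{lemma}

\begin{proof}
Theorem \ref{t-rees} gives $A\cap\hbar H=I$, which is injectivity. It also gives $I^k/(\hbar I^{k-1}+I^{k+1})=J^k/J^{k+1}$. So, by Lemma \ref{l-J}(ii), the image of $\hbar^{-k}I^k$ in $\bar H$ is spanned over $\Ab$ by the ordered monomials of degree at most $k$ in
$$z_1=u_{12}/\hbar,\qquad z_2=u_{21}/\hbar,\qquad z_3=(u_{11}-1)/\hbar .$$
Here the $u_{ij}$ are lifted to $A$ by the formula that defines them.

The operators $\xi_1=\hbar E_+^{(p)}$, $\xi_2=\hbar F_+^{(p)}$, $\xi_3=\hbar m$ are unit multiples of the three in the statement. They kill $\Ab$. The formula for $\Delta u_{ij}$ shows that $(\xi_iz_j)$ is an invertible diagonal matrix of scalars. On $\bar H$, the operator $\xi_3$ is a derivation, while $\xi_1,\xi_2$ are derivations twisted by $K_+^{\pm p}=(-1)^de^{\pm\pi ip\eta}$. The $z_j$ have even degree $d$. So on leading terms $\xi_i$ acts as $\partial/\partial z_i$, up to a nonzero constant and a sign on the coefficients. An element killed by all $\xi_i$ therefore lies in $\Ab$.
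\end{proof}

\begin{theorem}\label{t-quot}
Formula \eqref{e-R} defines a braiding on $\DD_\infty$. There is a braided monoidal equivalence $\Phi:\DD_\infty\to\QQ_\infty$ which preserves twists and sends $S_a$ to $L(a)$. It restricts to an equivalence $\DD\cong\QQ_1$.
\end{theorem}

\begin{proof}
We construct $\Phi$ from a Galois object, as in \cite{Ul}. Put $B'=\bigcup_k\hbar^{-k}I_B^k\subset B[\hbar^{-1}]$. This algebra is a union of torsion-free, hence rigid, objects. So $-\otimes B'$ is exact.

The unit of $B'$ is not divisible by $\hbar$. Otherwise $\hbar^{k-1}\in I_B^k$ for some $k$, and Theorem \ref{t-rees} would give $1\in I_B$. Thus, for each rigid $Y\subset B'$ containing the unit, the map $Y^*\to\one$ is onto. So $M\to M\otimes Y=[Y^*,M]$ is injective, and $-\otimes B'$ is faithful.

The coproduct of $A$ gives a coaction $\lambda:B\to A\otimes_RB$ and an isomorphism
$$\mathrm{can}:B\otimes B\to A\otimes_RB,\qquad b_1\otimes b_2\mapsto\lambda(b_1)(1\otimes b_2).$$
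Apply $\Pb$ to the fact that $J$ is a Hopf ideal. We get
$$\lambda(I_B)\subset I\otimes B+A\otimes I_B,\qquad \mathrm{can}^{-1}(I\otimes B)\subset I_B\otimes B+B\otimes I_B .$$
By the first inclusion, $\lambda$ extends to $B'\to H\otimes_RB'$. The resulting map $\mathrm{can}:B'\otimes B'\to H\otimes_RB'$ is injective, because its source is torsion-free. The elements $h\in H$ such that $h\otimes B'$ lies in its image form a subalgebra. By the second inclusion this subalgebra contains $\hbar^{-1}I$. So $\mathrm{can}$ is an isomorphism.

For an $H$-comodule $N$, finitely generated over $R$, let $\Phi(N)$ be the cotensor product $N\square_HB'$. Then
$$\Phi(N)\otimes B'\cong N\square_H(H\otimes_RB')\cong N\otimes_RB'.$$
After tensoring with $B'$ we see that $\Phi$ is exact and faithful, that multiplication in $B'$ makes it monoidal, and that $\Psi(N)=N\square_AB\to\Phi(N)$ is invertible for $N\in\CC$.

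Every $N$ is a quotient of an $R$-free comodule, and an $R$-free comodule embeds in an object of $\CC$ \cite{Se}. So $\Phi$ takes values in $\Qh$. For $R$-free comodules the braiding \eqref{e-R} and the twist are defined after inverting $\hbar$, and $\Phi$ sends them to the braiding and twist of $\Qh$. The latter have no pole at $\hbar=0$. Since $\Phi$ is exact and faithful, neither do the former. They pass to quotients, so $\DD_\infty$ and $\Phi$ are braided.

Every simple object of $\DD_\infty$ is a subquotient of a simple object of $\CC$. As an $H$-comodule, the latter is a direct sum of objects $S_a$. Since $\Phi(S_a)\cong L(a)$, the functor $\Phi$ is bijective on simple objects. By Lemmas \ref{l-pbw}, \ref{l-J}(i) and \ref{l-full}, it is fully faithful on $\DD$.

If $N$ is an extension of two simple objects and $\Phi(N)$ splits, then $\hbar N=0$, and so $N$ splits. An exact functor between length categories which is bijective on simple objects, and injective on $\Ext^1$ between them, is fully faithful with image closed under subquotients. By \eqref{e-pi} and Proposition \ref{p-dense}, this image is all of $\QQ_\infty$.
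\end{proof}

From now on $\hbar=0$. We write $j:\OO\to\QQ_1\cong\DD$ for the resulting exact braided monoidal functor.

\section{Fusion rules for standard modules}\label{s-std}

The aim of this section is Theorem \ref{t-std}. Write characters as series in a variable $x$, and define
$$\rk M=\lim_{x\to1^-}\frac{\ch M}{\ch V^{Vir}(c,0)}\qquad(M\in\OO).$$
For $\mathcal K_{r,s}$ the limit is $rs$. For a simple minimal module it is $0$, because the numerator of its character is a difference of two theta series with the same leading asymptotics. These modules span the Grothendieck group, so
\begin{equation}\label{e-rk}
\rk M=\dim jM .
\end{equation}

Let $U=U(Vir_{\le-2})$. It is a domain with the same character as $V^{Vir}(c,0)$. A module $M$ is a graded quotient of a free $U$-module on $\mu(M)$ generators, and a nonzero graded submodule of a free module contains a copy of $U$. Therefore
\begin{equation}\label{e-free}
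\rk M\le\mu(M),\quad\text{with equality if and only if $M$ is standard.}
\end{equation}
For the same reason, a standard module has no nonzero minimal submodule. By (V1), the quotient of $\Ver(a)$ by one singular vector of level $\ell$ has $\mu\le\ell=\rk$, so it is standard. In particular all $\mathcal K_{r,1}$ are standard.

\begin{lemma}\label{l-prod}
If $M$ and $N$ are standard, so is $M\boxtimes N$.
\end{lemma}

\begin{proof}
By Lemma \ref{l-nahm} and \eqref{e-rk}, $\mu(M\boxtimes N)\le\rk M\cdot\rk N=\rk(M\boxtimes N)$. Apply \eqref{e-free}.
\end{proof}

Call $M$ \emph{closed} if $\Hom(L,M)=\Ext^1(L,M)=0$ for all simple minimal $L$. For closed $M$ we have $\Hom(N,M)=\Hom(jN,jM)$ for all $N$ \cite{Ga}.

\begin{lemma}\label{l-closed}
Standard modules are closed.
\end{lemma}

\begin{proof}
We show, by descending induction on $r\le p$, that $\mathcal K_{r,1}\boxtimes M$ is closed for every standard $M$. The case $r=1$ is the lemma.

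By (V2), $\mathcal K_{p,1}$ is simple and not minimal. So $\mathcal K_{p,1}\boxtimes L^{Vir}(c,0)=0$, and hence $\mathcal K_{p,1}\boxtimes L=0$. As $\mathcal K_{p,1}$ is rigid and self-dual,
$$\Ext^i(L,\mathcal K_{p,1}\boxtimes M)=\Ext^i(\mathcal K_{p,1}\boxtimes L,M)=0\qquad(i=0,1).$$

For $2\le r\le p$, (V3) gives an exact sequence of standard modules
$$\mathcal K_{r-1,1}\boxtimes M\to\mathcal K_{r,1}\boxtimes(\mathcal K_{2,1}\boxtimes M)\to\mathcal K_{r+1,1}\boxtimes M\to0 .$$
The kernel of the first map is minimal, since the tensor product of $\DD$ is exact. So it is zero. The middle term is closed by induction, and the last term has no minimal submodule. Hence the first term is closed.
\end{proof}

\begin{lemma}\label{l-cover}
Let $P$ have a finite flag of Verma modules $\Ver(a)$. For every real $h$ there is a submodule $Q\subset P$, with all weights greater than $h$, such that $P/Q$ is standard.
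\end{lemma}

\begin{proof}
Let $P_1\subset P$ be the last proper step of the flag, and choose $Q_1\subset P_1$ by induction. Then $P/Q_1$ is an extension of a Verma module $\Ver(a)$ by the standard module $N=P_1/Q_1$.

By (V1), $N'$ is finitely presented over $U(Vir_{<0})$. So $H^0(Vir_{>0},N)$ and $H^1(Vir_{>0},N)$ are finite-dimensional. Choose a proper Verma submodule $\Ver(a')\subset\Ver(a)$ such that $h_{a'}$ exceeds $h$ and all weights of these two spaces. Its generator lifts to a singular vector of $P/Q_1$, and this lift is an $L_0$-eigenvector. Let $Q/Q_1$ be the submodule it generates. Then $P/Q$ is an extension of $\Ver(a)/\Ver(a')$ by $N$, so it is standard.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-std}]
By \eqref{e-bgg}, any $M\in\OO$ is a quotient of a module $P$ as in Lemma \ref{l-cover}, namely a sum of modules $P_{\mathbb S}(a)/(\hbar,\eps^k)$. If $h$ exceeds the lowest weights of all composition factors of $M$, then $Q$ maps to zero in $M$. The other assertions are Lemmas \ref{l-prod} and \ref{l-closed}.
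\end{proof}

As a first application we compute all composition factors, minimal ones included, in the fusion of two degenerate fields.

\begin{corollary}
Let $\mathcal V_{r,s}=\Ver(|rq-sp|)/\Ver(rq+sp)$ for $r,s\ge1$. In the Grothendieck group of $\OO$,
$$[\mathcal V_{r,s}\boxtimes\mathcal V_{r',s'}]=\sum_{i=1}^{\min(r,r')}\ \sum_{k=1}^{\min(s,s')}[\mathcal V_{r+r'+1-2i,\ s+s'+1-2k}].$$
\end{corollary}

\begin{proof}
The character of a standard module is a finite combination of Verma characters, and no nonzero combination of minimal characters has this form. So \eqref{e-nu} gives $\ch M=\nu(\chi_{jM})$ for standard $M$. Since $\nu$ is injective on symmetric Laurent polynomials, $j\mathcal V_{r,s}$ has the same $\chi$ as $W_{r,s}/\hbar$. Now use Lemma \ref{l-prod} and the Clebsch--Gordan rule.
\end{proof}

\section{Description of the category $\OO$}\label{s-main}

We first define $\TT$. The unipotent part of the twist of $\DD$ has the form $e^{2\pi i\eps}$, for a unique natural nilpotent endomorphism $\eps$. For $a\in\Gamma$, let $T_a\in\Pro\DD$ be the projective cover of $S_a$. It is dual to an indecomposable summand of the regular comodule $\bar H$.

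For a gap $a$, take $b,b'\in\Gamma$ as in \eqref{e-b}. Let $T_a$ be the smallest subobject of $T_b$ such that
\begin{itemize}
\item[(a)] $T_a$ contains the images of all morphisms $T_{b'}\to T_b$, and
\item[(b)] $\eps$ is injective on $T_b/T_a$.
\end{itemize}
Let $\TT\subset\Pro\DD$ be the full subcategory on the objects $T_a$, $a\ge0$. Its morphism spaces are linearly compact. For $k\ge0$ and $M_1,\dots,M_k\in\modT$ put
\begin{equation}\label{e-day}
(M_1*\cdots*M_k)[a]=\int^{a_1,\dots,a_k}M_1[a_1]\otimes\cdots\otimes M_k[a_k]\otimes\Hom(T_a,T_{a_1}\otimes\cdots\otimes T_{a_k}),
\end{equation}
where the coend is taken in linearly compact spaces. The case $k=0$ is the unit object. Composition of morphisms gives unit maps, and maps from $(M_1*M_2)*M_3$ and $M_1*(M_2*M_3)$ to $M_1*M_2*M_3$. The braiding and the twist of $\DD$ act on \eqref{e-day}. Theorem \ref{t-main} asserts that these data make $\modT$ a braided monoidal category equivalent to $\OO$.

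Let $P(a)=P_{\mathbb S}(a)/\hbar$, and let $P_a\in\Pro\OO$ be the system of its quotients in $\OO$. This is the projective cover of $L(a)$ in $\Pro\OO$. Apply Lemma \ref{l-cover} to the modules $P(a)/\eps^k$. It shows that $P_a$ is a cofiltered limit of standard modules.

More generally, let $N$ have a finite flag of modules $\Ver_{\mathbb S}(a)/\hbar$, and let $\widehat N$ be the system of its quotients in $\OO$. The same lemma gives
\begin{equation}\label{e-compl}
\Hom(P_w,\widehat N)=\Hom(P(w),N)\qquad(w\ge0),
\end{equation}
because $\Hom(P(w),Q)=0$ when all weights of $Q$ exceed $h_w$.

\begin{proposition}\label{p-T}
For all $a\ge0$ we have $jP_a\cong T_a$.
\end{proposition}

\begin{proof}
For $a\in\Gamma$ the exact functor $\Hom(P_a,-)$ kills minimal modules. So $jP_a$ is the projective cover of $jL(a)=S_a$.

Let $a$ be a gap. By (V1) and \eqref{e-bgg}, $P(a)=\Ver_{\mathbb S}(a)/\hbar$, and there is an exact sequence
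$$0\to P(a)\to P(b)\to\Ver_{\mathbb S}(b)/\hbar\to0 .$$
On the last term $\eps$ is injective, and $L(b')$ does not occur in it. By \eqref{e-compl}, $jP_a$ is a subobject of $T_b$ satisfying (a) and (b). So $T_a\subset jP_a$.

There is a nonzero map $P(b')\to P(a)$, and $T_a$ contains its image. The module $P(a)$ becomes simple over $\C((\eps))$, so the cokernel of this map has finite-dimensional weight spaces. Hence $\eps$ is nilpotent on $\Hom(T_w,jP_a/T_a)$ for every $w\in\Gamma$. By (b) it is also injective there. Thus $T_a=jP_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
By Theorem \ref{t-std}, each $P_{a_1}\boxtimes\cdots\boxtimes P_{a_k}$ is a cofiltered limit of standard modules. This includes $k=0$, since $V^{Vir}(c,0)$ is standard. By the same theorem and Proposition \ref{p-T}, $j$ induces isomorphisms of linearly compact spaces
\begin{equation}\label{e-multi}
\Hom(P_a,P_{a_1}\boxtimes\cdots\boxtimes P_{a_k})\cong\Hom(T_a,T_{a_1}\otimes\cdots\otimes T_{a_k})\qquad(k\ge0).
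\end{equation}
They respect composition, tensor products of morphisms, associators, braidings and twists, because $j$ does.

The $P_a$ are the projective covers of all simple objects. So, by \cite{Ga} and the case $k=1$, the rule $M[a]=\Hom(P_a,M)$ is an equivalence $\OO\to\modT$. Its inverse is $M=\int^aM[a]\otimes P_a$. Both $\boxtimes$ and $\Hom(P_a,-)$ preserve cokernels and products in $\Pro\OO$, so they commute with these coends. Hence \eqref{e-multi} identifies $(M_1\boxtimes\cdots\boxtimes M_k)[a]$ with \eqref{e-day}.

By naturality, the unit, associativity and braiding isomorphisms and the twist of $\OO$ are determined by their values on the $P_a$. So \eqref{e-multi} identifies them with the maps described after \eqref{e-day}.
\end{proof}

\section{Representations of the vertex operator algebra $\WW$}\label{s-W}

The algebra $\mathfrak g_{p,q}$ of \cite{FGST2} has generators $E_\pm,F_\pm,K$. The generators $E_+,F_+$ commute with $E_-,F_-$, and $K^{2pq}=1$. The remaining relations are
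\begin{gather*}
E_+^p=F_+^p=0,\qquad KE_+K^{-1}=e^{2\pi i/p}E_+,\qquad KF_+K^{-1}=e^{-2\pi i/p}F_+,\\
[E_+,F_+]=\frac{K^q-K^{-q}}{e^{\pi iq/p}-e^{-\pi iq/p}},
\end{gather*}
and the same relations for $E_-,F_-$ with $p$ and $q$ exchanged.

The coefficients of the $V_n$ with $n$ odd span a Hopf subalgebra $O\cong\C[PSL_2]$ of $O_\sigma$. These comodules have degrees in $2pq\Z$. So they form the symmetric category $\Rep PSL_2$, and they have trivial monodromy with all of $\UU$. Let $\GG$ be the braided monoidal category of $O$-modules of finite length in $\Ind\UU$, with tensor product $\otimes_O$.

\begin{proposition}\label{p-G}
The category $\GG$ is a finite ribbon category with nondegenerate braiding. It is the module category of a quasi-Hopf structure on the algebra $\mathfrak g_{p,q}$.
\end{proposition}

\begin{proof}
By Lemma \ref{l-J}(i), $\Ab$ is faithfully flat over $O$, and $\Ab/O^+\Ab$ has dimension $2p^3q^3$. The operators $E_\pm$, $F_\pm$ and $K=e^{\pi id/pq}$ satisfy the relations of $\mathfrak g_{p,q}$ on $\UU$. Their PBW monomials vanish on $O^+\Ab$, and they are linearly independent by the PBW theorem for the two quantum groups. So $\mathfrak g_{p,q}=(\Ab/O^+\Ab)^*$. By \cite{Ta}, $Y\mapsto Y/YO^+$ is an equivalence from $\GG$ to finite-dimensional $\mathfrak g_{p,q}$-modules, and objects of $\GG$ are flat over $O$.

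Thus $\otimes_O$ is exact. Every object is the cokernel of a map between free modules $N\otimes O$ with $N\in\UU$, and these are rigid. Hence $\GG$ is rigid, and the twist of $\UU$ makes it ribbon. The dimension of $Y/YO^+$ is the rank of $Y$ over $O$, so it is multiplicative. This gives the quasi-Hopf structure \cite[Section 6.1]{EGNO}.

Suppose $Y$ has trivial monodromy with $X_\pm\otimes O$. By Lemmas \ref{l-gauss} and \ref{l-J}(i), $Y$ is an $O_\sigma$-comodule with $K_\pm=1$, hence an $O$-comodule. So it is a Hopf module over $O$, that is, a multiple of the unit object.
\end{proof}

We use the following facts from \cite{TW} (see also \cite{FGST1}, \cite{AM1}, \cite{AM2}). The vertex operator algebra $\WW$ is $C_2$-cofinite, and its ideal $\mathcal R_{p,q}$ is a simple module. Every simple $\WW$-module is a direct sum of Virasoro modules $L(a)$. Finally,
$$\WW=V^{Vir}(c,0)\oplus W^+,\qquad W^+=\bigoplus_{n=3,5,\dots}n\,L\bigl((n+1)pq-p-q\bigr).$$

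Let $\Rep\WW$ be the category of finitely generated generalized modules. They are grading-restricted and of finite length \cite{Hu1}. By (V1) their finitely generated Virasoro submodules are noetherian, so they lie in $\Ind\OO$. By \cite{CMY1}, $\Rep\WW$ is the braided monoidal category of finite length local modules for the commutative algebra $\WW$ in $\Ind\OO$.

\begin{lemma}\label{l-lift}
For $M\in\Ind\OO$, the functor $j$ gives a bijection from local $\WW$-module structures on $M$ to local $j\WW$-module structures on $jM$. A Virasoro homomorphism $f$ is $\WW$-linear if and only if $jf$ is $j\WW$-linear.
\end{lemma}

\begin{proof}
A nonsplit extension between a minimal $L(a)$ and a nonminimal $L(w)$ is, up to contragredients, a quotient of $\Ver(a)$. So $w\in\{b,b'\}$ and $w<2pq$. Hence the summands $L(w)$ of $W^+$ have no extensions with minimal modules. This means that $\Hom(L(w),-)$ inverts every morphism that $j$ inverts. The same then holds for $\Hom(L(w)\boxtimes N,-)=\Hom(L(w),[N,-])$. Passing to direct limits, we get
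$$\Hom(W^+\boxtimes N,N_1)=\Hom(jW^+\otimes jN,jN_1)\qquad(N,N_1\in\Ind\OO).$$
A module structure is a map $W^+\boxtimes M\to M$. Associativity, locality and linearity of $f$ are equalities of maps defined on $W^+\boxtimes W^+\boxtimes M$ or $W^+\boxtimes M$. The lemma follows.
\end{proof}

The first assertion of the next lemma is a form of a result of McRae and Sopin \cite{MS2}.

\begin{lemma}\label{l-loc}
The algebra $j\WW$ is isomorphic to $O$. An $O$-module in $\Ind\DD$ is local if and only if it lies in $\Ind\UU$.
\end{lemma}

\begin{proof}
We have $j\WW=\bigoplus_{n\text{ odd}}nV_n$, so this is an ordinary commutative algebra with an action of $PSL_2$. It equals $j\mathcal R_{p,q}$, so by Lemma \ref{l-lift} it has no nontrivial invariant ideals. It has countable dimension, hence a homomorphism to $\C$. This gives an equivariant algebra map $j\WW\to O$. The map is injective by simplicity, and bijective by comparing multiplicities.

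Objects of $\UU$ have trivial monodromy with $O$, so $O$-modules in $\Ind\UU$ are local. Conversely, let $Y$ be local. The coaction $V_3\to\C^3\otimes O$, followed by the action on $Y$, is an isomorphism $V_3\otimes Y\to\C^3\otimes Y$. By naturality and locality, composing it with the monodromy of $V_3\otimes Y$ leaves it unchanged. So this monodromy is trivial, and Lemmas \ref{l-gauss} and \ref{l-pbw} give $Y\in\Ind\UU$.
\end{proof}

We can now spell out the category in Theorem \ref{t-W}. For $Y\in\Ind\DD$ and $a\in\Gamma$, write $Y[a]=\varinjlim\Hom(T_a,Y_0)$, the limit over finite-dimensional $Y_0\subset Y$. An object is a pair $(Y,M)$, where $Y\in\GG$, and $M\in\Ind(\modT)$ restricts to $Y[\,\cdot\,]$ on $\Gamma$ and is finite-dimensional at the gaps. The tensor product is
\begin{equation}\label{e-Wprod}
(Y_1,M_1)\otimes(Y_2,M_2)=\bigl(Y_1\otimes_OY_2,\ (M_1*M_2)/N\bigr),
\end{equation}
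where $N$ is the subfunctor generated by the kernels of $(Y_1\otimes Y_2)[a]\to(Y_1\otimes_OY_2)[a]$, $a\in\Gamma$. Associativity, braiding and twist are induced from $\modT$.

\begin{proof}[Proof of Theorem \ref{t-W}]
The first assertion is Proposition \ref{p-G}. By Lemmas \ref{l-lift} and \ref{l-loc}, a local $\WW$-module is the same as an object $M\in\Ind\OO$ with $jM\in\Ind\UU$, together with an $O$-module structure on $jM$. It has finite length exactly when $jM\in\GG$ and the minimal composition factors of $M$ are finite in number. With Theorem \ref{t-main}, this identifies $\Rep\WW$ with the category of pairs.

The tensor product over $\WW$ is the cokernel of the difference of the two actions,
$$W^+\boxtimes M_1\boxtimes M_2\to M_1\boxtimes M_2 .$$
By the proof of Lemma \ref{l-lift}, the source has no nonzero minimal quotient. So the image is generated by its values on $\Gamma$, which are the kernels used to define $N$. This gives \eqref{e-Wprod}. The associativity and braiding of local modules are induced from $\Ind\OO$, so the equivalence is braided, and so is the functor $(Y,M)\mapsto Y$.

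This functor is exact, and its kernel consists of the minimal modules. Any $Y\in\GG$ is $jM$ for some $M\in\Ind\OO$. By Lemma \ref{l-lift}, $M$ is a $\WW$-module, and some finitely generated submodule has the same image $Y$. Likewise, the graph of a morphism $jM_1\to jM_2$ in $\GG$ lifts to a $\WW$-submodule of $M_1\oplus M_2$. So $\GG$ is the Serre quotient of $\Rep\WW$ by the minimal modules.
\end{proof}

\section{Appendix: Proof of Theorem \ref{t-rees}}

We treat both identities at once. In the first case let $(\mathsf B,\mathsf I)=(A,I)$, and let $G$ be the forgetful functor on $\Ind\UU$. In the second let $(\mathsf B,\mathsf I)=(B,I_B)$ and $G=\Pb$. In both cases
$$\mathsf B/\hbar\mathsf B=G(\bar A),\qquad \mathsf I/\hbar\mathsf B=G(J),\qquad \mathsf B/\mathsf I=G(\Ab).$$
Multiplication and reduction give surjections
\begin{equation}\label{e-surj}
G(J\otimes_{\bar A}\cdots\otimes_{\bar A}J)\longrightarrow\mathsf I^k/\hbar\mathsf I^{k-1}\longrightarrow G(J^k),
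\end{equation}
and we must show that the second is injective.

Let $\mm$ be the augmentation ideal of $Z'\cong\C[SL_2]$. It is the ideal of a smooth point of a threefold. So the kernel of $\mm\otimes_{Z'}\mm\to\mm^2$ is the three-dimensional space $N_0=\Lambda^2(\mm/\mm^2)$, and $\bigoplus_k\mm^k$ is the tensor algebra of $\mm$ over $Z'$ modulo the ideal generated by $N_0$. By Lemma \ref{l-J}(ii), we obtain $J^k$ and the tensor powers of $J$ from those of $\mm$ by applying the exact functor $\bar A\otimes_{Z'}-$. Hence $\bigoplus_kJ^k$ is the tensor algebra of $J$ over $\bar A$ modulo the ideal generated by
$$N=\ker(J\otimes_{\bar A}J\to J^2)=\bar AN_0 .$$

It therefore suffices to show that, for $k=2$, the first map in \eqref{e-surj} kills $G(N)$. Its restriction to $G(N)$ is a map
$$G(N)\longrightarrow(\mathsf I^2\cap\hbar\mathsf B)/\hbar\mathsf I\ \subset\ \hbar\mathsf B/\hbar\mathsf I\cong G(\Ab).$$
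This map comes from a left $\bar A$-linear map $w:N\to\Ab$. In the second case this uses the full faithfulness of $\Pb$, and then $w$ is also a map of $\Ab$-comodules.

We claim that $w(N_0)\subset\C\cdot1$. The elements of $Z'$, and hence those of $N_0$, are invariant under the right coaction of $\Ab$. In the second case this proves the claim. In the first case, Lemma \ref{l-D} shows that $w$ commutes with the left action of $\mathfrak D$. So $w(N_0)$ has degree $0$ and is killed by $E_\pm$, $F_\pm$ and $e$. By Lemma \ref{l-J}(i) it lies in $O_\sigma$, where $e$ acts as the raising operator. A highest weight vector of degree $0$ in $O_\sigma$ is a scalar.

Now consider the right action of $\mathfrak D$ on $A$. It consists of comodule maps, so $\mathfrak D$ acts on $\mathsf B$ in both cases. This action preserves $\mathsf I$. By Lemma \ref{l-D}, it is compatible with multiplication through a coproduct with values in $\mathfrak D\otimes\mathfrak D$. Hence $w$ commutes with the right action of $\mathfrak D$, and $w|_{N_0}$ is an invariant functional.

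On $N_0$ this action comes from a left coaction of $O_\sigma$. The elements $u'_{12}$, $u'_{21}$ and $u'_{11}-1$ have left degrees $2pq$, $-2pq$ and $0$, so $N_0$ has the same three degrees. Thus $N_0$ is the simple three-dimensional comodule. An invariant functional vanishes on its two components of nonzero degree. It also vanishes on the remaining component, which lies in the image of $e$. So $w(N_0)=0$, and $w=0$ by $\bar A$-linearity. \qed

\end{document}
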